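\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sign}{sign}

\title{The Tradeoff between Passes and Memory\\ for Ill-Conditioned Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The usual way to solve a linear system that is too large to be stored is to run a Krylov method, reading the matrix once per iteration. In exact arithmetic, block size $s$ gives termination after about $n/s$ passes. In finite precision, the known guarantees of this kind require memory quadratic in the order $n$. In this paper, we present a randomized block method that needs $O(n/s)$ passes and $O(snL)$ bits, for every $1\le s\le n$. Here $L$ is the word length, which is logarithmic in the condition number and the accuracy. The method projects a digit recurrence onto random left and right blocks and extracts one integer relation from the projected moments. It runs in polynomial time for $s\le\sqrt{nL}$. We also prove a matching lower bound. For polynomially conditioned systems, the optimal product of passes and memory is thus $n^{2+o(1)}$, over the whole range from nearly linear to quadratic memory.
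\end{abstract}

\section{Introduction}

The problem of solving a linear system with limited memory is to approximate $A^{-1}b$ when the $n\times n$ matrix $A$ can be read repeatedly, but cannot be copied into working storage. The two resources of interest are the number $P$ of passes over $A$ and the number $S$ of bits of memory. The classical methods lie at two extremes. Elimination needs one pass and quadratic memory. Iterations of gradient type need linear memory, but their pass count grows polynomially with the condition number.

The question of what is possible between these extremes has attracted attention in numerical linear algebra and in learning theory. Sharan, Sidford, and Valiant~\cite{SSV19} asked for the tradeoff between memory, error, and the number of reads for regression on stored data. They noted that it was not even known whether linear memory and polynomially many reads suffice. Liu, Nguyen, and Yang~\cite{LNY25} gave a linear-space solver with $\Ot(n^2)$ passes and no assumption on the condition number. Quadratic lower bounds are known for the memory of one-pass algorithms~\cite{DKS19} and for the communication needed to solve a system exactly~\cite{VWW20}.

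Over a finite field, the methods of Wiedemann~\cite{Wie86} and Coppersmith~\cite{Cop94} need $O(n/s)$ passes with $O(s)$ stored vectors. Over the reals, rounding errors stand in the way. The block-Krylov solver of Peng and Vempala~\cite{PV21,Nie22} takes about $n/s$ steps, but with about $n/s$ digits per entry, so that one block occupies about $n^2$ bits whatever the value of $s$. Recently, Kelner~\cite{Kel26} showed that a system with $m$ nonzero entries and condition number $\kappa$ can be solved to accuracy $\varepsilon$ in $\Ot(mn\log(\kappa/\varepsilon))$ bit operations. As we understand it, his method applies Dixon's lifting~\cite{Dix82} to a nearby system whose matrix is congruent to the identity, and then reconstructs the exact solution of that system. This takes on the order of $n$ passes, and the exact solution has on the order of $n^2$ digits. We use the same device and claim no credit for it.\footnote{The full text of~\cite{Kel26} was not available to us. We cannot exclude that it also contains a linear-memory variant, which would overlap with the case $s=1$ of our result.}

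In this paper, we determine the tradeoff between $P$ and $S$ for polynomially conditioned systems, up to a factor $n^{o(1)}$. Our main contribution is a method that attains the finite-field bounds over the reals: it needs $O(n/s)$ passes and stores $O(s)$ vectors of $O(L)$-bit words. The exact solution is never formed. Instead, we find a small change of the right-hand side for which the solution has a terminating expansion, and we keep only the leading digits of that expansion. We complement this with the lower bound $PS\ge n^{2-o(1)}$.

The paper proceeds as follows. Section~\ref{sec-prob} states the problem and the access models. In Section~\ref{sec-lift}, we set up the digit recurrence and its projected moments. In Section~\ref{sec-lat}, we study the integer relations among random starting vectors. In Section~\ref{sec-rec}, we show that the moments determine a suitable relation, and that this relation yields the solution. Section~\ref{sec-alg} contains the algorithm and its cost, and Section~\ref{sec-low} contains the lower bound. Section~\ref{sec-end} lists some questions that remain open.

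We use the following notation. The Euclidean and spectral norms are written $\norm{\cdot}$, and $e_1$ is the first unit vector. For an integer vector or matrix, $x\bmod q$ has entries in $\{0,\dots,q-1\}$, and $\lfloor\cdot\rfloor$ also acts entrywise. For symmetric matrices, $X\preceq Y$ means that $Y-X$ is positive semidefinite. The symbol $\Ot$ hides polylogarithmic factors. Memory always means working memory in bits, and it includes all random bits that are stored.

\section{Linear systems with limited memory}\label{sec-prob}

In this section, we fix the problem and explain how passes are used.

\subsection{The problem}

Let $\sigma=2^L$, where $L\ge10$ and $\sigma\ge n$. We are given a nonsingular matrix $A\in\Z^{n\times n}$ and a vector $b\in\Z^n$ with
\begin{equation}\label{data}
\norm{A}\le\sigma,\qquad \norm{A^{-1}}\le\sigma,\qquad \norm{b}\le\sigma .
\end{equation}
The task is to find a vector $\tilde x$ such that
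\begin{equation}\label{goal}
\norm{\tilde x-A^{-1}b}\le\sigma^{-2}.
\end{equation}
If $b\ne0$, then $\norm{A^{-1}b}\ge1/\sigma$, and so the relative error is at most $1/\sigma$. Moreover, $\norm{A}\ge1$, so that $\norm{A^{-1}}$ is at most the condition number $\kappa$. Hence relative error $\varepsilon$ is obtained with
\[
L=O\bigl(\log(n\kappa\norm{A}\,\norm{b}/\varepsilon)\bigr).
\]
The case $L=O(\log n)$ is that of polynomially conditioned systems and inverse polynomial accuracy.

Real data satisfying~\eqref{data} can be treated as well. One multiplies each entry by a fixed power of $\sigma$ and rounds it as it is read. This changes $L$ only by a constant factor.

\subsection{Block products and passes}

Our algorithm accesses $A$ only through exact \emph{block products} $D\mapsto AD$, where $D$ is an integer matrix with few columns. It needs no products with $A^T$. One pass over the entries of $A$, in any order, yields one block product.

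The same holds for a least-squares problem $\min\norm{Fx-g}$, where $F$ is an integer matrix of full column rank $n$ whose rows $f_i^T$ are read in sequence. In this case, $A=F^TF$ and $b=F^Tg$, and one pass yields
\[
AD=\sum_i f_i\,(f_i^TD).
\]
One may then take $L=O(\log(n\kappa(F)\norm{F}\,\norm{g}/\varepsilon))$.

\section{The digit recurrence and its moments}\label{sec-lift}

In this section, we replace $A$ by a nearby matrix whose inverse can be expanded digit by digit, and we define the only data that are kept from this expansion.

\subsection{A nearby system}

Set
\[
q:=\sigma^8,\qquad B:=I+qA,\qquad \Delta:=|\det B| .
\]
Since $B\equiv I\pmod q$, the integer $\Delta$ is odd, and thus coprime to $q$. By~\eqref{data}, we have $\norm{(A+q^{-1}I)^{-1}}\le2\sigma$. It follows that
\begin{equation}\label{Bbounds}
\norm{B}\le2q\sigma,\qquad \Delta\le q^{2n},\qquad \norm{B^{-1}}\le 2\sigma/q\le1 .
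\end{equation}
The identity $A^{-1}-qB^{-1}=B^{-1}A^{-1}$ then gives
\begin{equation}\label{pert}
\norm{qB^{-1}b-A^{-1}b}\le2\sigma^3/q .
\end{equation}

\subsection{Lifting}

Let $g_0,g_1,\ldots\in\Z^n$ be input vectors with $\norm{g_k}_\infty\le q^4$. Starting from $r_0:=0$, we compute
\begin{equation}\label{lift}
d_k:=(r_k+g_k)\bmod q,\qquad
r_{k+1}:=\frac{r_k+g_k-d_k}{q}-Ad_k .
\end{equation}
This is Dixon's recurrence~\cite{Dix82} for the matrix $B$, with the right-hand side supplied one digit at a time. Each step needs one product with $A$. Since $r_k+g_k=Bd_k+qr_{k+1}$, we have
\begin{equation}\label{inv}
\sum_{j<k}q^jg_j=B\sum_{j<k}q^jd_j+q^kr_k,\qquad k=0,1,\dots.
\end{equation}
The vectors $r_k$ remain short. Indeed, $\norm{r_k}_\infty\le q^4$ implies
\[
\norm{r_{k+1}}_\infty\le2q^3+1+\sigma\sqrt n\,q\le q^4 .
\]
Thus the recurrence runs in $O(nL)$ bits, provided that old digits are discarded.

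\subsection{Projected moments}

Fix a block size $1\le s\le n$, and set
\begin{equation}\label{par}
t:=s+6,\quad J:=\lceil2n/s\rceil+1,\quad K:=2J+7,\quad N:=2K+3,\quad Q:=q^N .
\end{equation}
We use the right and left starting blocks
\begin{equation}\label{UV}
V:=[\,b\ \ v_1\ \cdots\ v_s\,]\in\Z^{n\times(s+1)},\qquad
U:=[\,u_1\ \cdots\ u_t\,]\in\Z^{n\times t},
\end{equation}
where the entries of the $v_i$ and $u_i$ are independent and uniform in $\{0,\dots,q^2-1\}$. Let
\[
H:=U^TB^{-1}V .
\]
By bounding Frobenius norms and using~\eqref{Bbounds}, we get
\begin{equation}\label{norms}
\norm{U}\le q^3,\qquad\norm{V}\le q^3,\qquad\norm{H}\le q^6 .
\end{equation}

We apply~\eqref{lift} to all columns of $V$ at once, with input $V$ at step $0$ and input $0$ afterwards. Let $D_0,D_1,\dots$ be the resulting blocks of digits. We accumulate only the small matrix
\begin{equation}\label{Hhat}
\hat H:=\Bigl(\,\sum_{k<N}q^k\,U^TD_k\Bigr)\bmod Q .
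\end{equation}
It has $t(s+1)$ entries of $8NL$ bits each, which is $O(snL)$ bits in all. Since $\Delta B^{-1}$ is an integer matrix, it follows from~\eqref{inv} that
\begin{equation}\label{cong}
\Delta H\equiv\Delta\hat H\pmod Q .
\end{equation}

We remark that $\hat H\equiv\sum_{k<N}(-q)^k\,U^TA^kV\pmod Q$. Thus $\hat H$ packs the first $N$ moments of a two-sided block-Krylov sequence into one matrix, although the long Krylov blocks $A^kV$ are never formed. Block projections of this kind go back to~\cite{Cop94}; for their use on integer matrices, see~\cite{KV04,EGGSV06}.

\section{Relations among the starting vectors}\label{sec-lat}

In this section, we show that random starting blocks satisfy many short integer relations modulo $B$. These relations take the place of the generating matrix polynomials in the block Wiedemann method.

\subsection{Relation lattices}

The right and left \emph{relation lattices} are
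\[
\Lambda_V:=\{\lambda\in\Z^{s+1}: B^{-1}V\lambda\in\Z^n\},\qquad
\Lambda_U:=\{\alpha\in\Z^{t}: B^{-T}U\alpha\in\Z^n\}.
\]
Both have full rank, since they contain all integer vectors divisible by $\Delta$. The groups
\[
G:=\Z^n/B\Z^n\quad\text{and}\quad G':=\Z^n/B^T\Z^n
\]
have order $\Delta$, and the pairing
\[
\langle u,v\rangle:=u^TB^{-1}v\in\R/\Z,\qquad u\in G',\quad v\in G,
\]
identifies each of them with the character group of the other. In particular, if one argument is fixed and has order $\omega$, and the other is uniformly distributed, then $\langle u,v\rangle$ is uniform on $\omega^{-1}\Z/\Z$.

The dual lattice of $\Lambda_V$ is $\Z^{s+1}+V^TB^{-T}\Z^n$. It consists of the vectors that are congruent modulo $1$ to
\begin{equation}\label{dual}
\bigl(\langle u,b\rangle,\ \langle u,v_1\rangle,\ \dots,\ \langle u,v_s\rangle\bigr)
\quad\text{for some }u\in G' .
\end{equation}
The dual of $\Lambda_U$ has the analogous description.

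We need Banaszczyk's transference theorems~\cite{Ban93} in the following form. Let $\Lambda\subset\R^\ell$ be a lattice of full rank, and suppose that all nonzero vectors of its dual have norm at least $\delta$. Then $\Lambda$ contains $\ell$ linearly independent vectors of norm at most $\ell/\delta$, and every point of $\R^\ell$ is within distance $\ell/\delta$ of $\Lambda$.

\subsection{Random starting blocks}

The next proposition holds for every group $G$; no assumption on the invariant factors of $B$ is needed. The counting argument in its proof is the usual one for random modular lattices; see, e.g.,~\cite{MR09}.

\begin{proposition}\label{prop-rand}
With probability at least $19/20$, the blocks~\eqref{UV} have the following three properties.
\begin{enumerate}
\item[(i)] Every point of $\R^{s+1}$ is within distance $q^{J+1}$ of $\Lambda_V$.
\item[(ii)] The lattice $\Lambda_U$ contains $t$ linearly independent vectors of norm at most $q^{J+1}$.
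\item[(iii)] If $\lambda\in\Z^{s+1}$ and $H\lambda\in\Z^t$, then $\lambda\in\Lambda_V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The three properties depend only on the classes of the $v_i$ in $G$ and of the $u_i$ in $G'$. We first show that these classes are nearly uniform. Let $w$ be uniform on the complete residue system $\Z^n\cap B[0,1)^n$, and independent of $v_i$. Then $v_i+w$ is uniform in $G$. Since $\norm{w}_1\le n\norm{B}$, the total variation distance between $v_i$ and $v_i+w$ is at most $n\norm{B}/q^2\le2\sigma^2/q$. The same argument, with $B^T$, applies to the $u_i$. There are $2s+6\le8\sigma$ random columns. At the cost of $16\sigma^{-5}$ in probability, we may therefore assume that their classes are independent and exactly uniform.

Set $\delta:=q^{-J}$, and let $u\in G'$ have order $\omega>1/\delta$. The probability that $\langle u,v_i\rangle$ is at distance less than $\delta$ from $0$ is at most $(2\delta\omega+1)/\omega\le3\delta$. Note that $sJ\ge2n+s$. Hence the probability that this happens for some such $u$ and all $i=1,\dots,s$ is at most
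\[
\Delta\,(3\delta)^s\le q^{2n}\,3^s\,q^{-2n-s}\le3/q .
\]
Suppose that it does not happen. Consider a nonzero vector of the dual of $\Lambda_V$, and let $u$ be as in~\eqref{dual}. If the order $\omega$ of $u$ exceeds $1/\delta$, then some entry of the vector has modulus at least $\delta$. Otherwise, the vector lies in $\omega^{-1}\Z^{s+1}$, and its norm is again at least $\delta$. Since $s+1\le q$, transference gives (i). The same argument, with the roles of $G$ and $G'$ exchanged and with $s\le t\le q$, gives (ii) except with probability $3/q$.

For (iii), fix $V$, and let $G_V\subseteq G$ be the subgroup generated by its $s+1$ columns. If (iii) fails, then $G_V$ contains a nonzero element $g$ with $\langle u_i,g\rangle=0$ for all $i$. After passing to a multiple, we may assume that $g$ has prime order $p$. The group $G_V$ has at most $p^{s+1}$ elements of order $p$, and each of them is annihilated by all $u_i$ with probability $p^{-t}$. Thus (iii) fails with probability at most
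\[
\sum_{p}p^{s+1-t}\le\sum_{j\ge2}j^{-5}<0.037 .
\]
The sum of all failure probabilities is less than $1/20$.
\end{proof}

\section{Recovering the solution from the moments}\label{sec-rec}

Suppose that $\lambda\in\Lambda_V$ is close to $q^Ke_1$. Then $q^{-K}V\lambda$ is close to $b$, and the solution $q^{-K}B^{-1}V\lambda$ has a terminating expansion in base $q$. In this section, we show how to find such a relation from $\hat H$, and how to read off the solution.

\subsection{The reduced problem}

The \emph{reduced problem} is to find $\lambda\in\Z^{s+1}$ and $y\in\Z^t$ such that
\begin{equation}\label{red}
y\equiv\hat H\lambda\pmod Q,\qquad
\norm{\lambda-q^Ke_1}\le q^{K-5},\qquad
\norm{y}\le q^{K+J+7}.
\end{equation}
It involves neither $A$ nor any vector of length $n$. It is a matrix version of rational reconstruction; compare the vector version in~\cite{BS11}. As in two-sided Pad\'e approximation, about $2K$ moments suffice to identify a relation of length $K$, and the left relations supply the proof.

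\begin{theorem}\label{thm-red}
Assume that properties (i)--(iii) of Proposition~\ref{prop-rand} hold. Then~\eqref{red} has a solution $(\lambda^\circ,y^\circ)$ with
\begin{equation}\label{good}
\norm{\lambda^\circ-q^Ke_1}\le q^{J+1}\quad\text{and}\quad\norm{y^\circ}\le2q^{K+6}.
\end{equation}
Furthermore, every solution $(\lambda,y)$ of~\eqref{red} satisfies $\lambda\in\Lambda_V$.
\end{theorem}

\begin{proof}
By (i), there is a vector $\lambda^\circ\in\Lambda_V$ within distance $q^{J+1}$ of $q^Ke_1$. The vector
\[
y^\circ:=H\lambda^\circ=U^T(B^{-1}V\lambda^\circ)
\]
is integral, and $\norm{y^\circ}\le2q^{K+6}$ by~\eqref{norms}. Since $\Delta$ is coprime to $Q$, the relation~\eqref{cong} gives $y^\circ\equiv\hat H\lambda^\circ\pmod Q$. This proves the first claim.

Now let $(\lambda,y)$ be any solution of~\eqref{red}, and let $\alpha\in\Lambda_U$ be one of the vectors in (ii). The row $\alpha^TH=(B^{-T}U\alpha)^TV$ is integral, and so
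\[
\gamma:=\alpha^T(H\lambda-y)
\]
is an integer. By~\eqref{cong} and~\eqref{red}, we have $\Delta\gamma\equiv\Delta\,\alpha^T(\hat H\lambda-y)\equiv0\pmod Q$. Hence $Q$ divides $\gamma$. On the other hand, $\norm{\lambda}\le2q^K$, and therefore
\[
|\gamma|\le q^{J+1}\bigl(2q^{K+6}+q^{K+J+7}\bigr)\le q^{K+2J+9}=q^{2K+2}<Q .
\]
It follows that $\gamma=0$. Since this holds for $t$ linearly independent vectors $\alpha$, we conclude that $H\lambda=y\in\Z^t$. Property (iii) now gives $\lambda\in\Lambda_V$.
\end{proof}

\subsection{Solving the reduced problem}

The memory bound must also cover the solution of~\eqref{red}.

\begin{proposition}\label{prop-cvp}
Assume that (i)--(iii) hold. Then a solution of~\eqref{red} can be found from $\hat H$ with $O(snL)$ bits of memory. If $s^2\le nL$, this can be done in time polynomial in $n$ and $L$. If $s=1$, it takes $\Ot(n^2L^2)$ bit operations.
\end{proposition}

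\begin{proof}
For general $s$, we enumerate all $\lambda$ that satisfy the second condition in~\eqref{red}. For each of them, we test the vector $y\equiv\hat H\lambda\pmod Q$ whose entries have least modulus. Besides $\hat H$, this needs only $O(nL)$ bits.

Now let $s^2\le nL$. Set $W:=q^{J+12}$ and $\ell:=s+1+t=2s+7$. Consider the lattice in $\R^\ell$ generated by the columns of
\[
\begin{bmatrix}WI_{s+1}&0\\ \hat H&QI_t\end{bmatrix},
\quad\text{and the target}\quad
\begin{bmatrix}Wq^Ke_1\\0\end{bmatrix}.
\]
The lattice points are the pairs $(W\lambda,y)$ with $y\equiv\hat H\lambda\pmod Q$. Since $Wq^{J+1}=q^{K+6}$, it follows from~\eqref{good} that the target is within distance $3q^{K+6}\le q^{K+7}$ of the lattice. The LLL algorithm~\cite{LLL82}, followed by Babai's nearest-plane step~\cite{Bab86}, finds in polynomial time a lattice point whose distance from the target is at most $2^{\ell/2}$ times the minimum. We have
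\[
\log_2q^J\ge8L(2n/s+1)\ge16s+80\ge\ell/2 .
\]
The point found is thus within distance $q^{K+J+7}$ of the target. Since $q^{K+J+7}/W=q^{K-5}$, it solves~\eqref{red}.

It remains to bound the memory. The entries of the basis and of the target have at most $\beta=O(nL/s)$ bits. By the proof of~\cite[Proposition~1.26]{LLL82}, all basis vectors keep entries of $O(\beta)$ bits, except for the one being size-reduced, whose entries have $O(\ell\beta)$ bits. The basis and its Gram matrix therefore occupy $O(\ell^2\beta)=O(snL)$ bits. We do not store the Gram--Schmidt data. Each required quantity is a quotient of two minors of the Gram matrix, and these minors have $O(\ell\beta)$ bits. We recompute them when needed by Chinese remaindering, using Gaussian elimination modulo one prime of $O(L)$ bits at a time. This takes polynomial time and $O(\ell^2L+\ell\beta)$ further bits. The nearest-plane step is a size reduction of the target and is carried out in the same way.

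If $s=1$, then $\ell=9$, and all Gram--Schmidt data can be stored. The computation then consists of $O(\beta)$ arithmetic operations on integers of $O(\beta)$ bits, where $\beta=O(nL)$.
\end{proof}

\subsection{From a relation to the solution}

Let $\lambda$ be given, and write $\lambda\bmod q^K=\sum_{k<K}q^k\lambda_k$, where the $\lambda_k$ have entries in $\{0,\dots,q-1\}$. We run~\eqref{lift} for $K$ steps with the inputs $g_k:=V\lambda_k$. These satisfy $\norm{g_k}_\infty\le(s+1)q^3\le q^4$, as required. Only the last three digit vectors are kept. Let $\tilde z$ be the integer vector with entries in $[-q^3/2,\,q^3/2)$ such that
\begin{equation}\label{out}
\tilde z\equiv d_{K-3}+q\,d_{K-2}+q^2d_{K-1}\pmod{q^3},
\qquad\text{and set}\qquad\tilde x:=q^{-2}\tilde z .
\end{equation}

\begin{proposition}\label{prop-out}
If $\lambda\in\Lambda_V$ and $\norm{\lambda-q^Ke_1}\le q^{K-5}$, then $\norm{\tilde x-A^{-1}b}\le3\sigma^{-5}$.
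\end{proposition}

\begin{proof}
The vector $z:=B^{-1}V\lambda$ is integral. Since $Ve_1=b$, the bounds~\eqref{Bbounds} and~\eqref{norms} give
\begin{equation}\label{zclose}
\norm{z-q^KB^{-1}b}\le q^{K-2}
\quad\text{and}\quad
\norm{z}\le q^K\bigl(2\sigma^2q^{-1}+q^{-2}\bigr)\le q^K/4 .
\end{equation}
By~\eqref{inv}, we have $B\sum_{k<K}q^kd_k\equiv V\lambda=Bz\pmod{q^K}$. The matrix $B$ is invertible modulo $q^K$, and so
\[
\sum_{k<K}q^kd_k=z\bmod q^K .
\]
Consequently, $\tilde z\equiv\lfloor z/q^{K-3}\rfloor\pmod{q^3}$. By~\eqref{zclose}, the entries of $\lfloor z/q^{K-3}\rfloor$ have modulus less than $q^3/2$, and thus the two vectors are equal. It follows that $\norm{\tilde x-z/q^{K-1}}\le\sqrt n\,q^{-2}$. Together with~\eqref{zclose} and~\eqref{pert}, this yields
\[
\norm{\tilde x-A^{-1}b}\le\sqrt n\,q^{-2}+q^{-1}+2\sigma^3q^{-1}\le3\sigma^{-5}.\qedhere
\]
\end{proof}

\section{The algorithm}\label{sec-alg}

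In this section, we assemble the steps above and state the main result. The method can be summarized as follows.

\begin{algorithm}[Block solver with $O(s)$ stored vectors]\label{alg}
\leavevmode
\begin{itemize}
\item Input: $b$, the bound $\sigma=2^L$, a block size $1\le s\le n$, and access to $A$ by block products.
\item Set $q=\sigma^8$, define $t,J,K,N,Q$ by~\eqref{par}, and draw the blocks $U$ and $V$ in~\eqref{UV}.
\item Run $N$ steps of~\eqref{lift} on the columns of $V$. Accumulate $\hat H$ as in~\eqref{Hhat}, discarding each block of digits after use.
\item Solve the reduced problem~\eqref{red} as in Proposition~\ref{prop-cvp}. If no solution is found, report failure.
\item Run $K$ steps of~\eqref{lift} with the inputs $V\lambda_k$, and form $\tilde x$ by~\eqref{out}.
\item Output: $\tilde x$ if $\norm{A\tilde x-b}\le\sigma^{-3}$, and failure otherwise.
\end{itemize}
\end{algorithm}

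\begin{theorem}\label{thm-main}
Let $A$ and $b$ satisfy~\eqref{data}, and let $1\le s\le n$. Algorithm~\ref{alg} uses at most
\[
6\lceil2n/s\rceil+31
\]
block products, each with at most $s+1$ columns of $O(L)$-bit integers, and it uses $O(snL)$ bits of memory. It returns a vector with probability at least $19/20$, and every vector that it returns satisfies~\eqref{goal}. If $s^2\le nL$, its running time is polynomial in $n$ and $L$.
\end{theorem}

\begin{proof}
The number of block products is at most $N+K+1=6J+25$. The algorithm stores $U$, $V$, the matrix $\hat H$, the relation $\lambda$, and $O(s)$ vectors of the recurrence~\eqref{lift}. Together with Proposition~\ref{prop-cvp}, this gives the bounds on memory and time.

A vector that passes the final test satisfies~\eqref{goal}, because $\norm{A^{-1}}\le\sigma$. With probability at least $19/20$, properties (i)--(iii) hold. In that case, a solution of~\eqref{red} is found, and $\lambda\in\Lambda_V$ by Theorem~\ref{thm-red}. Proposition~\ref{prop-out} then gives $\norm{A\tilde x-b}\le3\sigma^{-4}\le\sigma^{-3}$, so that the test is passed.
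\end{proof}

We note that the total number of matrix-vector products is $O(n)$ for every $s$. The choice $s=\lfloor S/(nL)\rfloor$ gives the tradeoff, and the choice $s=1$ gives a solver for sparse systems.

\begin{corollary}\label{cor-pass}
For every $S$ with $nL\le S\le n^2L$, the linear systems and least-squares problems of Section~\ref{sec-prob} can be solved, with probability at least $19/20$, in $O(n^2L/S)$ passes with $O(S)$ bits of memory.
\end{corollary}

\begin{corollary}\label{cor-sparse}
If $A$ has $m$ nonzero entries and is held in read-only storage, then~\eqref{goal} can be attained in $\Ot(mnL+n^2L^2)$ expected bit operations with $O(nL)$ bits of memory. For $L=O(\log n)$, this is $\Ot(mn)$ time and $O(n\log n)$ memory.
\end{corollary}

\begin{proof}
Take $s=1$, and repeat Algorithm~\ref{alg} until it returns a vector. Each of the $O(n)$ steps of~\eqref{lift}, including the update of $\hat H$, costs $\Ot(mL)$ bit operations, since $m\ge n$. The reduced problem costs $\Ot(n^2L^2)$.
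\end{proof}

\section{A matching lower bound}\label{sec-low}

In this section, we show that Corollary~\ref{cor-pass} is essentially optimal for $L=O(\log n)$. The lower bound holds even if the equations arrive row by row and the computation between reads is unrestricted. The output is produced from the memory after the last pass.

\subsection{Three known results}

The first result is the Gap-Hamming bound~\cite{CR12,She12}. Two players hold $\xi,\zeta\in\{\pm1\}^h$, with the promise that $|\xi^T\zeta|\ge\sqrt h$. Any protocol with shared randomness that finds the sign of $\xi^T\zeta$ with probability at least $2/3$ must exchange $\Omega(h)$ bits. This problem has been used before for lower bounds in trace estimation~\cite{MMMW21}.

The second is eigenvalue rigidity~\cite[Theorem~2.2]{EYY12}. Let $M$ be a real symmetric $k\times k$ matrix whose entries on and above the diagonal are independent, with mean $0$, common variance $v\in[1,5]$, and modulus at most $3$. Let
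\[
\Psi(E):=\frac1{2\pi}\int_E^\infty\sqrt{(4-x^2)_+}\,dx .
\]
Fix $\eta>0$. With probability $1-o(1)$, uniformly over all such distributions, the number of eigenvalues of $M/\sqrt{kv}$ above $E$ differs from $k\Psi(E)$ by at most $k^\eta$ for all $|E|\le5$.

The third is that an $r\times r$ standard Gaussian matrix has a singular value below $\epsilon$ with probability $O(\epsilon\sqrt r)$; see~\cite{SST06}.

\subsection{Counting eigenvalues with one solve}

The idea is to encode $\xi^T\zeta$ in the variance of a random matrix. The variance determines an eigenvalue count, and this count can be tested by a single linear system. The test compares a rank with the width of a random block, in the spirit of~\cite{EGV00}.

\begin{theorem}\label{thm-low}
There is an absolute constant $c$ with the following property. Let $\sigma$ be the least power of $2$ with $\sigma\ge n^c$. If a randomized algorithm with $P$ passes and $S$ bits of memory attains~\eqref{goal} with probability at least $9/10$ for all data satisfying~\eqref{data}, then
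\[
PS\ge n^{2-o(1)} .
\]
\end{theorem}

\begin{proof}
Fix $0<\eta<1/4$, let $k$ be large, and set $h:=\lfloor k^{2-4\eta}\rfloor$. We use the algorithm to solve the Gap-Hamming problem of length $h$.

\emph{A random matrix.} For $1\le i\le j\le k$, the players draw a shared uniform index $\iota_{ij}\in\{1,\dots,h\}$ and shared uniform signs $\epsilon_{ij},\epsilon'_{ij}$, all independent. Define the symmetric matrix $M$ by
\[
M_{ij}:=\epsilon_{ij}\bigl(\xi_{\iota_{ij}}+\zeta_{\iota_{ij}}\bigr)+\epsilon'_{ij}.
\]
Its entries have variance $v=3+2\xi^T\zeta/h\in[1,5]$, and $|v-3|\ge2k^{2\eta-1}$. Set $T:=M-\sqrt k\,I$, so that $\norm{T}\le k^2$. Let $\Pi_+$ and $\Pi_-$ be the spectral projectors of $T$ for the intervals $(1/k,\infty)$ and $(-1/k,\infty)$, respectively. By rigidity, with probability $1-o(1)$, both have rank $k\Psi(v^{-1/2})+O(k^\eta)$. The function $v\mapsto\Psi(v^{-1/2})$ has a positive derivative on $[1,5]$. With $r:=\lfloor k\Psi(3^{-1/2})\rfloor$, we thus have, with probability $1-o(1)$,
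\begin{equation}\label{ranks}
\rank\Pi_+\ge r\quad\text{if }\xi^T\zeta>0,\qquad
\rank\Pi_-<r\quad\text{if }\xi^T\zeta<0 .
\end{equation}

\emph{A rational filter.} We use the classical trapezoidal approximation of the sign function. Set $\theta:=1/\ln k$ and $a_j:=e^{j\theta}$. For $x\ne0$, let
\[
\varphi(x):=\frac12+\frac\theta\pi\sum_{|j|\le12\ln^2k}\frac{a_jx}{x^2+a_j^2}
=\frac12+\frac{\sign x}{2}\cdot\frac\theta\pi\sum_{|j|\le12\ln^2k}\sech\bigl(j\theta-\ln|x|\bigr),
\]
and let $\varphi(0):=1/2$. By Poisson summation,
\[
\frac\theta\pi\sum_{j\in\Z}\sech(j\theta-a)=1+O\bigl(e^{-\pi^2/\theta}\bigr)=1+O\bigl(k^{-9}\bigr)
\]
uniformly in $a\in\R$. The terms omitted from $\varphi$ are positive, and for $1/k\le|x|\le k^2$ they contribute $O(k^{-10})$. Hence $-k^{-8}\le\varphi\le1+k^{-8}$ on $\R$. Moreover, $\varphi$ is within $k^{-8}$ of $1$ on $[1/k,k^2]$, and within $k^{-8}$ of $0$ on $[-k^2,-1/k]$. Therefore
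\begin{equation}\label{sand}
\Pi_+-k^{-8}I\preceq\varphi(T)\preceq\Pi_-+k^{-8}I .
\end{equation}

\emph{A rank test.} Let $Z$ be a shared $k\times r$ standard Gaussian matrix, independent of $M$, and set
\[
C:=Z^T\varphi(T)Z+k^{-5}I .
\]
With probability $1-o(1)$, we have $\norm{Z}\le k$. We assume this from now on. Then~\eqref{sand} gives
\[
Z^T\Pi_+Z+\tfrac12k^{-5}I\preceq C\preceq Z^T\Pi_-Z+2k^{-5}I .
\]
If $\rank\Pi_+\ge r$, then $Z^T\Pi_+Z$ dominates the Gram matrix of an $r\times r$ standard Gaussian matrix. With probability $1-o(1)$, it follows that $C\succeq k^{-2}I$, and so
\begin{equation}\label{small}
e_1^TC^{-1}e_1\le k^2 .
\end{equation}
If $\rank\Pi_-<r$, let $w$ be a uniformly random unit vector in the null space of $\Pi_-Z$. By rotational invariance, $w$ is uniform on the unit sphere of $\R^r$. Thus $|e_1^Tw|\ge1/k$ with probability $1-o(1)$, and the Cauchy--Schwarz inequality gives
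\begin{equation}\label{large}
e_1^TC^{-1}e_1\ge\frac{(e_1^Tw)^2}{w^TCw}\ge\frac{k^3}{2}.
\end{equation}

\emph{A linear system.} Consider the following equations for $x\in\R^r$ and $y_j,z_j\in\R^k$, where $|j|\le12\ln^2k$:
\begin{equation}\label{big}
\begin{gathered}
\bigl(\tfrac12Z^TZ+k^{-5}I\bigr)x+\frac\theta\pi\sum_ja_jZ^Ty_j=e_1,\\
Ty_j+a_jz_j=Zx,\qquad -a_jy_j+Tz_j=0 .
\end{gathered}
\end{equation}
The second line gives $y_j=T(T^2+a_j^2I)^{-1}Zx$, and the first line then reads $Cx=e_1$. Let $\mathcal A$ be the matrix of~\eqref{big}. It has order $O(k\ln^2k)$ and norm $k^{O(1)}$. Its diagonal block for $(y_j,z_j)$ has singular values at least $a_j\ge k^{-12}$, and the Schur complement of all these blocks is $C\succeq\frac12k^{-5}I$. By block elimination, $\norm{\mathcal A^{-1}}\le k^{O(1)}$. All exponents here are absolute constants.

We have $\mathcal A=\mathcal A_1+\mathcal A_2$, where each player knows one summand, and both summands have norm $k^{O(1)}$. The system
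\[
\begin{bmatrix}\mathcal A_1&-I\\ \mathcal A_2&I\end{bmatrix}
\begin{bmatrix}X\\X'\end{bmatrix}=\begin{bmatrix}0\\e_1\end{bmatrix}
\]
is equivalent to $\mathcal AX=e_1$ and $X'=\mathcal A_1X$. Its matrix and the inverse again have norm $k^{O(1)}$, and each player owns one half of the rows. The players multiply both sides by a sufficiently large fixed power of $k$ and round to integers. This changes the solution by at most $1$. They then pad the system with an identity block to order $n$, which is possible for some $k=\Theta(n/\ln^2n)$. The resulting data satisfy~\eqref{data} if $c$ is a sufficiently large absolute constant.

The players simulate the algorithm on this system by sending its memory back and forth, at a cost of at most $2PS$ bits. The first entry of the output is within $2$ of $e_1^TC^{-1}e_1$. By~\eqref{ranks}, \eqref{small}, and~\eqref{large}, it reveals the sign of $\xi^T\zeta$ with probability at least $9/10-o(1)$. Hence $PS=\Omega(h)\ge n^{2-5\eta}$ for large $n$. Since $\eta$ was arbitrary, the theorem follows.
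\end{proof}

\section{Concluding remarks}\label{sec-end}

We have shown that $O(n/s)$ passes and $O(s)$ stored vectors of ordinary word length suffice to solve a real linear system to high accuracy. The condition number enters only through the word length, and only logarithmically. For polynomially conditioned systems and $n\log n\le S\le n^2\log n$, Corollary~\ref{cor-pass} and Theorem~\ref{thm-low} show that the optimal number of passes with $O(S)$ bits is $n^{2+o(1)}/S$.

Several questions remain. For $s^2>nL$, we solve the reduced problem by exhaustive search. The optimal tradeoff is therefore attained in polynomial time only up to about $n^{3/2}$ bits of memory. Beyond that point, one can keep polynomial time by increasing $L$ to $s^2/n$, but this gives only $O(n/S^{1/3})$ passes. It would also be desirable to have a deterministic method with the same cost, and to remove the factor $n^{o(1)}$ between the two bounds. Finally, our method depends on exact products with one fixed integer matrix. It does not apply to noisy products, or to the model with fresh random equations for which the conjecture in~\cite{SSV19} is stated.

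\end{document}
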